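\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\id}{\mathrm{id}}
\newcommand{\one}{\mathbf 1}
\newcommand{\tl}{\triangleleft}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
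\newcommand{\fN}{\mathfrak N}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bD}{\mathbb D}
\newcommand{\bE}{\mathbb E}
\newcommand{\bG}{\mathbb G}
\newcommand{\bI}{\mathbb I}
\newcommand{\bJ}{\mathbb J}
\newcommand{\bK}{\mathbb K}
\newcommand{\bL}{\mathbb L}
\newcommand{\bM}{\mathbb M}
\newcommand{\bT}{\mathbb T}
\newcommand{\KC}{KK^{\cC}}

\begin{document}
\title{Inclusions of Stably Finite C*-algebras from Tensor Categories: realization and classification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove counterparts of Popa's realization and classification theorems for inclusions of nuclear, stably finite C*-algebras. Every countable unitary tensor category acts amenably and outerly on a unital simple AF-algebra. Hence every standard invariant comes from an inclusion of simple AF-algebras. Amenable outer actions of unitary tensor categories on unital, separable, simple, nuclear, $\cZ$-stable, finite C*-algebras are classified by their tracial completions together with equivariant $KK$-theory. For strongly outer actions of fusion categories on monotracial algebras satisfying the UCT, the equivariant $KK$-class, the unit and the trace on $K_0$ suffice. This classifies the corresponding C*-discrete inclusions, irreducible or not.
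\end{abstract}

\section{Introduction}

Two theorems of Popa relate finite index subfactors to their standard invariants. Every standard invariant is realized by a subfactor \cite{Pop95,PS03}, and a strongly amenable one is realized by exactly one hyperfinite subfactor \cite{Pop90,Pop94}. Both can be read as statements about actions of unitary tensor categories (UTCs) on $\mathrm{II}_1$-factors. Which standard invariants occur in the hyperfinite factor $\cR$ is a problem going back to Jones \cite{Jon83}.

For C*-algebras, the categorical side of this picture is in place. Hern\'andez Palomares and Nelson \cite{HPN23} described irreducible C*-discrete inclusions $A\subset D$ as crossed products $D=A\rtimes\bD$, where a UTC $\cC$ acts outerly on $A$ and $\bD$ is a C*-algebra object. Hataishi and Hern\'andez Palomares \cite{HHP25} removed the irreducibility assumption. They also showed when an irreducible inclusion completes to a discrete subfactor. In both papers the action of $\cC$ is an input, which leaves two questions. Which categories act on the C*-algebraic analogues of $\cR$? And what is lost on passing to the completion? The analogues we have in mind form the class
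\[
\fN=\{\text{unital, separable, simple, nuclear, $\cZ$-stable C*-algebras with a tracial state}\}.
\]

Concerning the first question, every countable UTC acts outerly on a non-nuclear monotracial algebra \cite{HHP20}, and on the Cuntz algebra $\mathcal O_2$ \cite{Kit24,GKN26}. Within $\fN$, actions have been constructed for particular categories. These include fusion categories \cite{CHPJ24} and the representation categories of several compact quantum groups of Kac type \cite{Kit26}.

Concerning the second, Gabe and Szab\'o classified amenable outer actions of discrete groups on Kirchberg algebras \cite{GS24}. Amenable, strongly outer group actions are the subject of the recent preprint \cite{Pre26}, and we claim no priority for groups. For tensor categories acting on algebras in $\fN$, the classification results known to us assume a special form of the action, such as an AF decomposition \cite{CHPJ24} or the Rokhlin property \cite{GPS26}. Arano, Kitamura and Kubota \cite{AKK24} introduced the theory $\KC$ with the classification of inclusions as a goal.

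Section 2 sets up notation and defines amenability of an action. Every action of an amenable UTC is amenable. In Section 3 we answer the first question.

\begin{thmalpha}[Theorem \ref{thm:AF} and Corollary \ref{cor:AF}]\label{A}
Every countable UTC has an amenable outer action on a unital simple AF-algebra. Every standard invariant of an extremal finite index subfactor is the standard invariant of an inclusion of unital simple AF-algebras.
\end{thmalpha}
\noindent We use Kitamura's equivariant form \cite{Kit24} of Kumjian's Toeplitz algebras \cite{Kum04}, which are purely infinite. Rescaling the generating correspondence until its dimension is less than one makes them stably finite. For groups, Suzuki \cite{Suz22} obtained stably finite algebras from Pimsner algebras by taking crossed products with flows. Our AF-algebras generally have many traces, so Theorem \ref{A} does not decide Jones' problem for $\cR$.

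Sections 4 and 5 answer the second question. An action $\bA$ on $A\in\fN$ extends to an action $\bar\bA$ on the tracial completion $\iota_A:A\to\bar A$. If $A$ has a unique trace, then $\bar A\cong\cR$.

\begin{thmalpha}[Theorem \ref{thm:main}]\label{B}
Let $\bA$ and $\bB$ be amenable outer actions of a countable UTC $\cC$ on $A,B\in\fN$. Then $\bA\cong\bB$ if and only if there are a $\|\cdot\|_2$-preserving isomorphism $\Theta:\bar\bA\to\bar\bB$ and an invertible $\kappa\in\KC(A,B)$ such that
\[
\kappa_*[1_A]=[1_B]\ \text{ in } K_0(B),\qquad [\iota_B]\circ\kappa=[\Theta\circ\iota_A]\ \text{ in }\KC(A,\bar B).
\]
\end{thmalpha}
\noindent There is no UCT assumption, and no restriction on the trace simplices. For fusion categories, Popa's theorem lets us remove the completion from the invariant. An action on a monotracial algebra is \emph{strongly outer} if its extension to $\cR$ is outer.

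\begin{thmalpha}[Theorem \ref{thm:fusion}]\label{C}
Let a unitary fusion category $\cC$ act strongly outerly on monotracial $A,B\in\fN$ satisfying the UCT. The actions are isomorphic if and only if there is an invertible $\kappa\in\KC(A,B)$ with $\kappa_*[1_A]=[1_B]$ and $\tau_B\circ\kappa_*=\tau_A$ on $K_0(A)$.
\end{thmalpha}
\noindent Corollary \ref{cor:incl} restates Theorems \ref{B} and \ref{C} for C*-discrete inclusions.

The strategy of lifting morphisms along the trace-kernel extension is Schafhauser's \cite{Sch20}, developed further in \cite{CGSTW,Sch24}. Our absorption argument adapts the proof of property (SI) by Matui and Sato \cite{MS12} and its version for group actions \cite{Sza21}. The main device is Corollary \ref{cor:retract}. It moves compact perturbations of a stabilized morphism back into the ultrapower, and yields both existence and uniqueness of lifts. We rely throughout on the Cuntz pair picture of $\KC$ due to Gir\'on Pacheco, Kitamura and Neagu \cite{GKN24}.

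\tableofcontents

\section{Preliminaries}

We fix a strict UTC $\cC$ with unit $\one$ and countably many simple objects $\Irr(\cC)$. Its tensor product is written by juxtaposition and its dimension function is $d$. The symbol $\boxtimes$ denotes the relative tensor product. Hilbert modules over separable algebras are assumed countably generated.

\subsection{Actions and representations}

A \emph{$\cC$-algebra} is a C*-algebra $A$ with a unitary tensor functor $\bA$ from $\cC$ to non-degenerate $A$-$A$ correspondences. We use the blackboard form of a letter for the action, and write $a\in\bA$ when $a$ lies in some fiber $\bA(X)$. The action is \emph{outer} if the functor is fully faithful. For a Hilbert $A$-module $H$, put
\[
H\tl X=H\boxtimes_A\bA(X),\qquad \bL_H(X)=\cL(H,H\tl X),\qquad \bK_H(X)=\cK(H,H\tl X).
\]
The product of $a\in\bL_H(X)$ and $b\in\bL_H(Y)$ is $ab=(a\tl Y)\circ b$. Frobenius reciprocity turns $a\mapsto a^*$ into an involution $\bL_H(X)\to\bL_H(\bar X)$. In this way $\bL_H$ is a C*-algebra object \cite{JP17}, $\bK_H$ is an ideal in it, and $\bA=\bK_A$. We extend the inner product by $\langle\eta,\xi\boxtimes a\rangle=\langle\eta,\xi\rangle a\in\bA(X)$ for $\xi,\eta\in H$.

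A \emph{morphism} $\phi:\bA\to\bB$ is a natural, multiplicative family of linear maps with $\phi(a)^*\phi(b)=\phi(a^*b)$ for $a,b\in\bA(X)$. These are the cocycle morphisms of \cite{AKK24,GN23}, so isomorphism means cocycle conjugacy. They preserve the involution. We write $\phi\approx_u\psi$ if $\Ad u_n\circ\phi\to\psi$ pointwise for some unitaries $u_n\in B$.

A \emph{representation} of $\bA$ on a Hilbert $B$-module $H$ is a possibly degenerate morphism $\sigma:\bA\to\bL_H$. If it is non-degenerate, then $a\boxtimes\xi\mapsto\sigma(a)\xi$ is a unitary $\bA(X)\boxtimes H\to H\tl X$. Thus representations can be composed using $\boxtimes$. They can also be pushed forward along a surjective morphism $q$, which we denote by $q_*$. We will use the C*-algebra
\[
\cP(\sigma)=\{T\in\cL(H): T\sigma(a)-\sigma(a)T\in\bK_H\text{ for all }a\in\bA\}.
\]

Kernels, matrix and function algebras, and pullbacks along surjections are formed fiberwise. Every countable subset of a $\cC$-algebra lies in a separable $\cC$-subalgebra. If $\bI$ is an ideal in one of our algebra objects, an approximate unit of $\bI(\one)$ is a right approximate unit for every fiber of $\bI$, and a left one by the involution. The usual convexity argument \cite{Arv77} therefore gives approximate units that are quasicentral for all fibers.

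\subsection{Completely positive maps, amenability and outerness}\label{sec:cp}

Let $A$ be unital and put $\cM(X,Y)=\cL(\bA(X),\bA(Y))\cong\bA(Y\bar X)$. A natural family of linear maps $\psi:\bA\to\bL_H$ induces maps $\cM(X,Y)\to\cL(H\tl X,H\tl Y)$. These commute with $\tl\, Z$ and are bimodular over the morphisms of $\cC$. As in \cite{JP17}, $\psi$ is \emph{completely positive} (cp) if they are positive whenever $X=Y$.

Such a map has a Stinespring dilation. Let $H_Z$ be the separated completion of $\bigoplus_X\cM(X,Z)\odot(H\tl X)$ for the inner product
\[
\langle s\odot\xi,t\odot\eta\rangle=\langle\xi,\psi(s^*t)\eta\rangle .
\]
The map $(t\odot\xi)\boxtimes z\mapsto(t\tl Z)\odot(\xi\boxtimes z)$ is an isometry $H_\one\tl Z\to H_Z$. It is onto, since by duality every element of $\cM(X,Z)$ has the form $(t\tl Z)\circ f$ with $t\in\cM(X\bar Z,\one)$ and $f$ in $\cC$. Composition with $\bA(Z)=\cM(\one,Z)$ now defines a representation $\rho$ on $H_\one$, and $\psi=W^*\rho(\cdot)W$ for the adjointable map $W\xi=1\odot\xi$. We call $\rho$ \emph{the dilation} of $\psi$. It is characterized by the fact that the vectors $\rho(a)^*W\xi$, with $a\in\bA(X)$ and $\xi\in H\tl X$, span a dense submodule.

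For a ucp map $\gamma:A\to\cL(H)$, let $\gamma^0:\bA\to\bL_H$ equal $\gamma$ at $\one$ and vanish at all other simple objects. It is cp. Indeed, on $\cM(X,X)$ it compresses to the isotypic blocks, applies the canonical expectations $\cM(Y,Y)\to A$ for $Y$ simple, and then applies $\gamma$. We call a representation \emph{induced} if it is the dilation of some $\gamma^0$. By the characterization above, composing an induced representation with a non-degenerate one gives an induced representation, with $\gamma\boxtimes1$ in place of $\gamma$.

\begin{defn}\label{def:amen}
An action on a unital separable C*-algebra $A$ is \emph{amenable} if there are induced representations $\rho_n$ of $\bA$ on Hilbert $A$-modules, and vectors $\zeta_n$ with $\langle\zeta_n,\zeta_n\rangle=1$, such that $\langle\zeta_n,\rho_n(a)\zeta_n\rangle\to a$ for all $a\in\bA$.
\end{defn}

The dilation of $(\id_A)^0$ is the regular correspondence $\bigoplus_{Y\in\Irr(\cC)}\bA(Y)\boxtimes\bA(\bar Y)$. The amplified quasicentral approximation property of \cite{GKN26} provides vectors as above in its infinite multiple. So that property implies amenability. By \cite{GKN26} it holds for every action of an amenable UTC, and in particular of a fusion category.

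\begin{lem}\label{lem:amen}
If $\bA$ is amenable, every unital representation $\sigma$ of $\bA$ is a pointwise norm limit of compressions of induced representations by adjointable isometries.
\end{lem}
\begin{proof}
Compose $\rho_n$ with $\sigma$ and use the isometries $\xi\mapsto\zeta_n\boxtimes\xi$.
\end{proof}

Outerness enters our classification only through the next result. It is due to Kishimoto for automorphisms \cite{Kis81}, to Izumi in finite depth \cite[Theorem 7.5]{Izu02}, and to Hern\'andez Palomares and Mukohara in general \cite{HPM}.

\begin{thm}\label{thm:free}
Let $\cC$ act outerly on a unital separable simple C*-algebra $A$. Let $X\ne\one$ be simple, $a\in\bA(X)$ and $\varepsilon>0$. Every non-zero hereditary subalgebra of $A$ contains a positive element $c$ with $\|c\|=1$ and $\|cac\|<\varepsilon$.
\end{thm}

\begin{cor}\label{cor:excise}
In this situation, let $f$ be a pure state on $A$, extended by zero to the other simple fibers. For every finite set $F$ of elements of simple fibers and every $\varepsilon>0$, there is $c\in A_+$ with $\|c\|=1$ and $\|c(a-f(a))c\|<\varepsilon$ for all $a\in F$.
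\end{cor}
\begin{proof}
Excision \cite{AAP86} handles $F\cap A$. If $c$ satisfies some of the estimates and $\eta$ is small, then so does every positive contraction $c'$ in the hereditary subalgebra generated by $(c-1+\eta)_+$, because $\|cc'-c'\|\le\eta$. Apply Theorem \ref{thm:free} to the remaining elements one at a time.
\end{proof}

\subsection{Equivariant \texorpdfstring{$KK$}{KK}-theory}

A \emph{Cuntz pair} over $D$ consists of representations $\phi,\psi$ of $\bA$ on one Hilbert $D$-module $H$ with $\phi(a)-\psi(a)\in\bK_H$ for all $a$. We use the following facts about separable $\cC$-algebras.

\begin{itemize}
\item[(K1)] \cite{AKK24} The groups $\KC(A,D)$ are the morphisms of an additive category. The theory is homotopy invariant, Morita invariant and Bott periodic, and it has a forgetful functor $\Res$ to $KK$. Every element is a composite of classes of proper equivariant correspondences and inverses of such classes.
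\item[(K2)] \cite{GKN24} The group $\KC(A,D)$ consists of the homotopy classes $[\phi,\psi]$ of Cuntz pairs. If $[\phi,\psi]=0$, the pair is stably operator homotopic. That is, there are a representation $\sigma$ and a norm continuous path of unitaries $u_t\in\cP(\phi\oplus\sigma)$ with $u_0=1$ and $\Ad u_1\circ(\phi\oplus\sigma)=\psi\oplus\sigma$.
\item[(K3)] \cite{GKN24} If $[\phi,\psi]=0$, there are a representation $\sigma$ and unitaries $u_n$, with $u_n-1$ compact, such that $\Ad u_n\circ(\phi\oplus\sigma)\to\psi\oplus\sigma$ pointwise in norm.
\end{itemize}

For non-separable $D$, we define $\KC(A,D)$ as the direct limit over the separable $\cC$-subalgebras of $D$.

\subsection{Tracial completions}

Let $B\in\fN$. It has stable rank one and strict comparison with respect to its tracial states \cite{Ror04}. For $x\in\bB(X)$, put $\|x\|_2=\sup_{\tau\in T(B)}\tau(x^*x)^{1/2}$. If $(u_i)$ is a finite Pimsner--Popa basis of $\bB(X)$, then $b\mapsto\sum_i\tau(u_i^*bu_i)$ is a bounded trace. Hence $\|bx\|_2\le C_X\|b\|_2\|x\|$ for a constant $C_X$, and all operations are uniformly $\|\cdot\|_2$-continuous on bounded sets. The action therefore extends to the \emph{tracial completion} $\bar B$, obtained by completing the unit ball for $\|\cdot\|_2$.

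The letter $\omega$ denotes a free ultrafilter on a countable set. We write $B_\omega$ for the norm ultrapower and $B^\omega=\bar B^\omega$ for the $\|\cdot\|_2$-ultrapower. They form the \emph{trace-kernel extension} of $\cC$-algebras
\[
0\longrightarrow J\longrightarrow B_\omega\overset{q}{\longrightarrow}B^\omega\longrightarrow0 .
\]
The algebra $B_\omega$ has stable rank one, and so has cancellation of projections. Every unitary of $B^\omega$ lifts to a unitary: represent it by invertible elements and take their polar parts.

\section{Realization on AF-algebras}

\subsection{A Toeplitz algebra of small dimension}

For $X,Y\in\cC$, consider the correspondence
\[
\Gamma(Y,X)=\bigoplus_{Z,Z'\in\Irr(\cC)}\cC(Z',YZX)
\]
over $c_0(\Irr(\cC))$. The minimal projections $\delta_Z$ and $\delta_{Z'}$ support the indicated summand on the left and on the right respectively. Composition of morphisms gives associative unitaries $\Gamma(Y,X)\boxtimes\Gamma(Y',X')\cong\Gamma(Y'Y,XX')$. Let $\cQ$ be the universal UHF algebra. Then $\bB(X)=\Gamma(\one,X)\otimes\cQ$ is an action on $B=c_0(\Irr(\cC))\otimes\cQ$, and
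\begin{equation}\label{eq:corner}
\delta_\one\bB(X)\delta_\one=0\qquad\text{for simple }X\ne\one .
\end{equation}

Choose a sequence $(Y_n)$ in which every simple object occurs infinitely often. Choose non-zero projections $p_n\in\cQ$ with
\[
r:=\sum_n\tau_\cQ(p_n)\,d(Y_n)<1 .
\]
Let $\cQ$ act on the left of $p_n\cQ$ through an isomorphism $\cQ\cong p_n\cQ p_n$, and put
\[
H_n=\Gamma(Y_n,\one)\otimes p_n\cQ,\qquad H=\bigoplus_nH_n,\qquad \cF=\bigoplus_{k\ge0}H^{\boxtimes k}.
\]
The unitaries $\bB(X)\boxtimes H_n\cong\Gamma(Y_n,X)\otimes p_n\cQ\cong H_n\boxtimes\bB(X)$ make $H_n$, and hence $\cF$, a representation of $\bB$.

Let $T\subset\cL(\cF)$ be the Toeplitz algebra, generated by $B$ and the creation operators $S_\xi$. The sets $\bB(X)S_{H_n}$ and $S_{H_n}\bB(X)$ have the same closed span in $\bL_\cF(X)$. By the involution, the same is true with $S_{H_n}^*$ in place of $S_{H_n}$. It follows that $\bT(X)=\overline{\operatorname{span}}\,\bB(X)T$ is an action on $T$. The fiber $\bT(X)$ is densely spanned by the elements $S_\xi bS_\eta^*$, where $b\in\bB(X)$ and $\xi,\eta$ are possibly empty tensors of vectors from the $H_n$.

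Compression to $H^{\boxtimes0}$ gives contractions $\Phi:\bT(X)\to\bB(X)$. Fix $Z\in\Irr(\cC)$. For those $n$ with $Y_n=\one$, let $s_n$ be the creation operator of $\delta_Z\otimes p_n\in H_n$. For $x\in\bT(X)$ we have
\begin{equation}\label{eq:sn}
\|s_n^*(x-\Phi(x))s_n\|\to0,\qquad s_n^*\Phi(x)s_n\in\bB(X),\qquad\|s_n^*\Phi(x)s_n\|=\|\delta_Z\Phi(x)\delta_Z\| .
\end{equation}
For the first assertion, note that $s_n^*S_\xi bS_\eta^*s_n=0$ for large $n$ unless $\xi$ and $\eta$ are both empty. The other two hold because $s_n^*bs_n$ is the image of $\delta_Zb\delta_Z$ under the isomorphism $\cQ\cong p_n\cQ p_n$.

\begin{lem}
The algebra $T$ is simple.
\end{lem}
\begin{proof}
Let $I$ be a proper ideal. If $I\cap B\ne0$, then $I$ contains some $\delta_Z$, and so contains $\langle H,\delta_ZH\rangle$. Every simple object occurs in some $Y_nZ$, so $B\subset I$, which is impossible. Thus $T\to T/I$ is isometric on $B$, and \eqref{eq:sn} gives $\Phi(I)=0$. For $x\in I$ and tensors $\xi,\eta\in\cF$ we obtain $\langle\xi,x\eta\rangle=\Phi(S_\xi^*xS_\eta)=0$. Hence $I=0$.
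\end{proof}

In particular $\delta_\one$ is full. So $\bA_0(X)=\delta_\one\bT(X)\delta_\one$ is an action on the unital simple algebra $A_0=\delta_\one T\delta_\one$. We put $\bA=\bA_0\otimes\cQ$.

\begin{lem}\label{lem:outer}
The action $\bA$ is outer.
\end{lem}
\begin{proof}
By Frobenius reciprocity it suffices to show that an $A$-central $v\in\bA(X)$ vanishes when $X\ne\one$ is simple. The element $v^*v$ is a scalar. Taking $Z=\one$ above, we have $s_n\in A$ and $\|s_n^*vs_n\|=\|vs_n^*s_n\|=\|v\|$. By \eqref{eq:corner} and \eqref{eq:sn}, the left side tends to zero.
\end{proof}

\begin{lem}\label{lem:Tamen}
The action $\bA$ is amenable.
\end{lem}
\begin{proof}
It suffices to treat $\bA_0$. Its representation on $G=\delta_\one\cF$ is induced from the summand $G\delta_\one$. Indeed, the non-trivial simple fibers compress to zero by \eqref{eq:corner}. The summand generates $G$, because $G\delta_Z$ is recovered by duality from $(G\tl\bar Z)\delta_\one$, which is spanned by $\bA_0(\bar Z)G\delta_\one$. Hence the representation on $\delta_\one\cF\boxtimes_BT\delta_\one$ is induced too.

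Fix $m,k\ge1$ and put $H'=\bigoplus_{n\le m}H_n$. Let $Q_j\in M(T)$ be the projection onto $H'^{\boxtimes j}\boxtimes\cF$. It commutes with $\bB$. Define a decreasing sequence of positive elements by
\[
w_j^2=\tfrac1kQ_1+\tfrac{k-j}k(1-Q_1)\quad(0\le j<k),\qquad w_j=0\quad(j\ge k).
\]
Let $\mu$ run over a frame of $H'^{\boxtimes j}$ made of finite frames of the modules $\delta_ZH'^{\boxtimes j}$, and put
\[
\zeta^{(l)}=\sum_{j\ge0}\sum_\mu\mu\boxtimes w_{j+l}S_\mu^* .
\]
This is a multiplier of $\cF\boxtimes_BT$. It does not depend on the frames, it commutes with $\bB$, and $S_\eta^*\zeta^{(0)}=\zeta^{(l)}S_\eta^*$ for $\eta\in H'^{\boxtimes l}$. For $l\le k$,
\[
\langle\zeta^{(l)},\zeta^{(l)}\rangle=\sum_{j<k-l}\Big(\tfrac1kQ_{j+1}+\tfrac{k-l-j}k(Q_j-Q_{j+1})\Big)=1-\tfrac lk .
\]
As the $w_j$ commute and decrease, $1-\max(l,l')/k\le\langle\zeta^{(l')},\zeta^{(l)}\rangle\le1$. For $\xi\in H'^{\boxtimes l'}$, $\eta\in H'^{\boxtimes l}$ and $b\in\bB$, we have
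\[
\langle\zeta^{(0)},S_\xi bS_\eta^*\,\zeta^{(0)}\rangle=S_\xi\,\langle\zeta^{(l')},\zeta^{(l)}\rangle\,bS_\eta^* .
\]
So the vectors $\zeta^{(0)}\delta_\one$ satisfy Definition \ref{def:amen} as $m,k\to\infty$.
\end{proof}

\subsection{Traces and the realization theorem}

\begin{lem}\label{lem:traces}
The algebra $A$ has a tracial state, and $K_0(A)$ separates its tracial states.
\end{lem}
\begin{proof}
Let $\tau_0$ be the trace on $B$ with $\tau_0(\delta_Z)=d(Z)$. It induces a trace on the operators of any Hilbert $B$-module, compatibly with tensor products \cite[Section 1]{LN04}. Since $\sum_{Z'}\dim\cC(Z',YZ)\,d(Z')=d(Y)d(Z)$, the trace induced on $\cL(H)$ restricts to $r\tau_0$ on $B$. The trace induced on $\cL(\cF)$ therefore has the finite value $\sum_kr^k$ at $\delta_\one$. This gives a tracial state on $A_0$, and so on $A$.

Every tracial state of $A_0$ extends to a densely finite trace $\tau$ on $T$. We show that the numbers $\tau(\delta_Z)$, which determine $\tau|_B$, also determine $\tau$. We have $\tau(S_\xi S_\eta^*)=\tau(S_\eta^*S_\xi)$, and $S_\eta^*S_\xi$ lies in $B$ or is a creation or annihilation operator. So it suffices to prove that $\tau(S_\zeta)=0$ for $\zeta\in\delta_ZH^{\boxtimes k}\delta_Z$ and $k\ge1$.

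This $\cQ$-correspondence is a sum of correspondences $p\cQ$, with $\tau_\cQ(p)<1$ and left action an isomorphism onto $p\cQ p$. On each of them, $\zeta\mapsto\tau(S_\zeta)$ is $\cQ$-central, and it is $L^2$-bounded by the Cauchy--Schwarz inequality. It is thus given by a central vector of the $\cR$-bimodule $pL^2(\cR)$. That bimodule is irreducible of right dimension less than one, so the vector is zero.
\end{proof}

\begin{thm}[Theorem \ref{A}]\label{thm:AF}
The algebra $A$ is a unital simple AF-algebra, and $\cC$ acts on it amenably and outerly.
\end{thm}
\begin{proof}
By Lemmas \ref{lem:outer} and \ref{lem:Tamen}, it remains to show that $A$ is AF. The Toeplitz algebra $T$ is nuclear \cite{Kat04} and $KK$-equivalent to $B$ \cite{Pim97}. So $A$ belongs to $\fN$ and satisfies the UCT, $K_1(A)=0$, and $K_0(A)$ is a rational vector space. By Lemma \ref{lem:traces}, the image of $K_0(A)$ is dense in $\operatorname{Aff}T(A)$. Hence $A$ has real rank zero \cite[Theorem 7.2]{Ror04}. Together with stable rank one and strict comparison, this shows that $K_0(A)$ is a simple dimension group with state space $T(A)$. Therefore $A$ has the Elliott invariant of an infinite dimensional unital simple AF-algebra. Algebras in $\fN$ satisfying the UCT are classified by this invariant; see \cite[Theorem A]{CGSTW} and the references there.
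\end{proof}

\begin{cor}\label{cor:AF}
Every standard invariant of an extremal finite index subfactor is realized by an inclusion of unital simple AF-algebras. In particular, every number in $\{4\cos^2(\pi/n):n\ge3\}\cup[4,\infty)$ is the Watatani index of an irreducible inclusion of this kind.
\end{cor}
\begin{proof}
By \cite{PS03}, the invariant is realized by a subfactor $N\subset M$ with $N\cong M$. We may therefore regard $X={}_NL^2(M)_M$ as an $N$-$N$ bimodule. Apply Theorem \ref{thm:AF} to the UTC generated by $X$. The algebra $\cL(\bA(X))$ is a corner of a matrix algebra over $A$, so it is simple and AF. The inclusion $A\subset\cL(\bA(X))$ has index $d(X)^2$, and its Jones tower consists of the algebras $\cL(\bA(X\bar XX\cdots))$. By outerness, its higher relative commutants are those of $N\subset M$. For the last assertion, use the Temperley--Lieb--Jones invariants \cite{Pop95}.
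\end{proof}

\section{Lifting along the trace-kernel extension}

In this section $A$ is unital, separable and nuclear, and its action is amenable.

\subsection{Exactness}

Let $0\to I\to E\overset q\to D\to0$ be an extension of separable $\cC$-algebras. We do not assume that it is semisplit. Every Hilbert $D$-module has the form $q_*H$: embed it in $\ell^2(D)$ and take the preimage in $\ell^2(E)$. Compact operators lift along $q_*$, and so do adjointable operators, by the noncommutative Tietze theorem.

\begin{lem}\label{lem:replift}
Every representation $\sigma$ of $\bA$ over $D$ is a direct summand of $q_*\tilde\sigma$ for some representation $\tilde\sigma$ over $E$.
\end{lem}
\begin{proof}
Zero representations lift, so assume that $\sigma$ is unital and acts on $q_*H$. Induced representations lift as well: lift $\gamma$ by the Choi--Effros theorem and dilate. By Lemma \ref{lem:amen} there are thus contractive cp maps $\psi_n:\bA\to\bL_H$ with $q_*\psi_n\to\sigma$.

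We now argue as in \cite{Arv77}. Pass to a rapidly convergent subsequence. Successively replace $\psi_{n+1}$ by
\[
(1-e)^{1/2}\psi_{n+1}(\cdot)(1-e)^{1/2}+e^{1/2}\psi_n(\cdot)e^{1/2},
\]
with $e$ far out in a quasicentral approximate unit of the kernel of $\bL_H\to\bL_{q_*H}$. This does not change $q_*\psi_{n+1}$. On any prescribed finite set, it makes $\|\psi_{n+1}(a)-\psi_n(a)\|$ as close as we like to the corresponding norm in the quotient. The new sequence converges to a cp lift $\psi=W^*\tilde\sigma(\cdot)W$ of $\sigma$. Since $\sigma$ is a unital morphism, $q_*W$ is an adjointable isometry intertwining $\sigma$ and $q_*\tilde\sigma$.
\end{proof}

\begin{lem}\label{lem:Psurj}
For every representation $\rho$ on a Hilbert $E$-module $H$, the map $\cP(\rho)\to\cP(q_*\rho)$ is surjective.
\end{lem}
\begin{proof}
Lift a given element to $T\in\cL(H)$, and let $(a_k)$ be dense in the simple fibers of $\bA$. Then $[T,\rho(a_k)]$ is a compact perturbation of an element $r_k$ with $q_*r_k=0$. From a quasicentral approximate unit, choose $d_n\in\cK(H)_+$ with $\sum d_n^2=1$ strictly and $\|[d_n,\rho(a_k)]\|<2^{-n}$ for $k\le n$. Since $r_kd_n\in\bK_{HI}$, we can choose positive contractions $e_n\in\cK(HI)$ with
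\[
\|[e_n,\rho(a_k)]\|<2^{-n},\qquad\|r_kd_n(1-e_n)\|<2^{-n}\qquad(k\le n).
\]
The strict sum $N=\sum d_ne_nd_n$ lies in $\cP(\rho)$, satisfies $q_*N=0$, and makes every $r_k(1-N)$ compact. So $T(1-N)$ is a lift in $\cP(\rho)$.
\end{proof}

\begin{lem}\label{lem:move}
Let $(\phi,\psi)$ be a Cuntz pair over $E$, and let $(q_*\phi,\chi)$ be a Cuntz pair over $D$ with class zero. Then there are representations $\rho,\sigma$ over $E$ with
\[
[\phi,\psi]=[\rho,\psi\oplus\sigma],\qquad q_*\rho=\chi\oplus q_*\sigma .
\]
\end{lem}
\begin{proof}
Apply (K2) to $(q_*\phi,\chi)$. By Lemma \ref{lem:replift}, we can enlarge the added representation so that it has the form $q_*\sigma$. By Lemma \ref{lem:Psurj}, the path lifts to a path of unitaries $u_t\in\cP(\phi\oplus\sigma)$ with $u_0=1$. Put $\rho=\Ad u_1\circ(\phi\oplus\sigma)$.
\end{proof}

\begin{prop}\label{prop:exact}
Every extension of $\cC$-algebras induces a natural six-term exact sequence in $\KC_*(A,-)$.
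\end{prop}
\begin{proof}
Direct limits are exact, so we may consider a separable extension as above. If $q_*[\phi,\psi]=0$, Lemma \ref{lem:move} with $\chi=q_*\psi$ replaces the pair by one whose difference lies in $\bK_{HI}$. Its restriction to $HI$ is a Cuntz pair over $I$. The module $\{h\in C([0,1],H):h(1)\in HI\}$ gives a homotopy between the two pairs over $E$. So $\KC(A,-)$ is half exact. The mapping cone argument of \cite[Section 21.4]{Bla98} uses only half exactness and homotopy invariance. It gives a long exact sequence, which Bott periodicity makes cyclic.
\end{proof}

\subsection{Absorption}

For the rest of the section, assume also that $A$ is simple and its action is outer. Let $B\in\fN$ be a $\cC$-algebra, and let $\theta:\bA\to\bB^\omega$ be a unital morphism. It is injective. Putting $\bE=q^{-1}(\theta(\bA))\subset\bB_\omega$ and $\pi=\theta^{-1}q$, we obtain an extension
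\[
0\longrightarrow J\longrightarrow E\overset\pi\longrightarrow A\longrightarrow0 .
\]
Fix a separable unital $\cC$-subalgebra $E_0\subset E$ that maps onto $A$, and put $J_0=E_0\cap J$.

Let $H$ be a Hilbert $J_0$-module. We say that a ucp map $\psi:\bA\to\bL_H$ is \emph{implemented} by $V:H\to J$ if
\begin{equation}\label{eq:impl}
V(\eta)^*xV(\xi)=\langle\eta,\psi(\pi x)\xi\rangle\qquad(x\in\bE_0,\ \xi,\eta\in H).
\end{equation}
Taking $x=1$ shows that $V$ is an isometric module map. It extends to $H\tl X\to\bJ(X)$ by $V(\xi\boxtimes z)=V(\xi)z$. Taking $x\in J_0$ shows that $J_0V(H)=0$. If $\psi$ is a representation, then
\begin{equation}\label{eq:intw}
xV(\xi)=V(\psi(\pi x)\xi),
\end{equation}
as one sees by expanding the inner product of the difference with itself.

\begin{prop}\label{prop:abs}
Every map $\gamma^0$ with $\gamma:A\to\cL(H)$ ucp is implemented. So is every unital representation of $\bA$ on $H$.
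\end{prop}
\begin{proof}
The unknowns in \eqref{eq:impl} are the values of $V$ on a countable dense set. They are subject to countably many conditions, and the conditions with $x=1$ bound them and force them into $J$. By the diagonal argument in $B_\omega$, it suffices to solve finitely many conditions approximately. In particular, pointwise limits of implemented maps are implemented. By naturality, we need only consider $x$ in simple fibers.

Consider $\gamma^0$. Fix finitely many vectors $\xi_i$, a finite set $F$ of such $x$, and a pure state $f$ on $A$. We claim that there are finitely many $d_{rk}\in A$ and $c_{rki}\in J_0$, with $1\le r\le m$, such that
\begin{equation}\label{eq:nuc}
\langle\xi_i,\gamma(a)\xi_j\rangle\approx\sum_{r,k,l}f(d_{rk}^*ad_{rl})\,c_{rki}^*c_{rlj}\qquad(a\in\pi(F)\cap A)
\end{equation}
to any given accuracy. By nuclearity, the cp map $a\mapsto[\langle\xi_i,\gamma(a)\xi_j\rangle]$ approximately factors through a matrix algebra. The GNS representation of $f$ is faithful, so the first factor is a limit of sums of maps $a\mapsto[f(d_k^*ad_l)]$. A square root of the Choi matrix of the second factor supplies the $c_{rki}$. This proves the claim.

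Lift $d_{rk}$ to $\tilde d_{rk}\in E$. Let $F'$ consist of the elements $\tilde d_{rk}^*x\tilde d_{r'l}$ with $x\in F$, and let $\varepsilon>0$. Apply Corollary \ref{cor:excise} to $\pi(F')$, and lift the resulting element $c$ to a positive contraction $h\in E$. Put $g=h(1-e)$, with $e$ far out in an approximate unit of $J$. Then
\[
\|g^*(y-f(\pi y))g\|<\varepsilon\qquad(y\in F').
\]
Choose a positive contraction $z\in J$ with $\|zc_{rki}-c_{rki}\|<\varepsilon$ for all indices. Represent $z$ and $g^*g$ by sequences of positive contractions $z_n$ and $b_n$ in $B$. Then $\sup_\tau\tau(z_n)\to0$ along $\omega$. On the other hand, $\inf_\tau\tau((b_n-1+\varepsilon)_+)$ has a positive limit, because $q(g^*g)=\theta(c^2)$ and $(c^2-1+\varepsilon)_+$ is full in $A$. By strict comparison,
\[
(z_n-\varepsilon/2)_+^{\oplus m}\precsim(b_n-1+\varepsilon)_+\qquad\text{for $\omega$-most }n.
\]
This gives contractions $s_1,\dots,s_m\in B_\omega$ with
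\[
s_r^*s_{r'}=\delta_{rr'}(z-\varepsilon)_+,\qquad\|g^*gs_r-s_r\|\le\varepsilon .
\]
Hence $s_r^*g^*ygs_{r'}=\delta_{rr'}f(\pi y)z+O(\varepsilon)$ for $y\in F'$. The elements $v_i=\sum_{r,k}\tilde d_{rk}\,g\,s_r\,c_{rki}$ therefore satisfy
\[
v_i^*xv_j=\sum_{r,k,l}f(d_{rk}^*\pi(x)d_{rl})\,c_{rki}^*c_{rlj}+O(\varepsilon)\qquad(x\in F).
\]
The sum vanishes when $x$ lies in a non-trivial fiber, and otherwise it is the right side of \eqref{eq:nuc}. So $\gamma^0$ is implemented.

Next, suppose that $V$ implements $\psi$, and let $(\rho,W)$ be the dilation of $\psi$. By Frobenius reciprocity, \eqref{eq:impl} extends to $x\in\cL(\bE_0(X),\bE_0(Y))$, $\xi\in H\tl X$ and $\eta\in H\tl Y$. Comparing with the inner product in Section \ref{sec:cp}, we see that
\[
\rho(\pi x)^*W\xi\longmapsto x^*V(\xi)\qquad(x\in\bE_0(X),\ \xi\in H\tl X)
\]
is well defined and implements $\rho$. Thus induced representations are implemented, and so are their compressions by adjointable isometries. Lemma \ref{lem:amen} completes the proof.
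\end{proof}

Let $\sigma$ be any representation of $\bA$ on $H$, and put $K=J_0\oplus H$. Define
\[
i:\bE_0\to\bA\oplus\bL_K,\quad i(x)=\big(\pi x,\ x\oplus\sigma(\pi x)\big),\qquad\bG=i(\bE_0)+(0\oplus\bK_K).
\]
Then $G$ is a $\cC$-algebra, and it is an extension of $A$ by $\cK(K)$. On $J_0$, the morphism $i$ is the inclusion of a full corner of $\cK(K)$.

\begin{cor}\label{cor:retract}
There is a morphism $\Lambda:\bG\to M_2(\bE)$ with $\Lambda(i(x))=x\oplus0$ for $x\in\bE_0$ and $\Lambda(\bK_K)\subset M_2(\bJ)$.
\end{cor}
\begin{proof}
Write $H=H_1\oplus H_0$ with $H_1=\sigma(1)H$. Let $V_1$ implement $\sigma$ on $H_1$, and let $V_0$ implement $(f(\cdot)1)^0$ on $H_0$, for some state $f$. Define $U:K\to J\oplus J$ by
\[
U(z\oplus\xi_1\oplus\xi_0)=\begin{pmatrix}z+V_1(\xi_1)\\V_0(\xi_0)\end{pmatrix}.
\]
It is isometric because $J_0V_1(H_1)=0$. So $\Lambda(|\eta\rangle\langle\zeta|)=U(\eta)U(\zeta)^*$, for $\eta\in K\tl X$ and $\zeta\in K$, defines a morphism $\bK_K\to M_2(\bJ)$. It sends $i(x)$ to $x\oplus0$ when $x\in\bJ_0$. By \eqref{eq:intw}, we have $\Lambda(i(x)k)=(x\oplus0)\Lambda(k)$ for $x\in\bE_0$ and $k\in\bK_K$. The involution gives the same identity for products in the other order. Therefore $\Lambda(i(x)+k)=(x\oplus0)+\Lambda(k)$ is a well defined morphism.
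\end{proof}

\subsection{Existence and uniqueness of lifts}

A \emph{lift} of $\theta$ is a unital morphism $\phi:\bA\to\bB_\omega$ with $q\phi=\theta$. It takes values in $\bE$.

\begin{thm}\label{thm:lift}
\begin{enumerate}
\item[(1)] Let $s\in\KC(A,E)$. Suppose that $\pi_*s=[\id_A]$ and that $s_*[1_A]$ maps to $[1]$ in $K_0(B_\omega)$. Then $s$ is the class of a lift of $\theta$.
\item[(2)] If two lifts $\phi,\psi$ of $\theta$ have the same class in $\KC(A,E)$, then $\phi\approx_u\psi$ in $B_\omega$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Choose $E_0$ so that $s=[\phi_+,\phi_-]$ for a Cuntz pair over $E_0$. Add the zero representation on the module $E_0$ to both members. Apply Lemma \ref{lem:move} to $\pi$, with $\chi=\id_\bA\oplus\pi_*\phi_-$. We obtain a representation $\sigma$ on a Hilbert $E_0$-module $H'$, and a representation $\rho$ on $E_0\oplus H'$, with
\[
s=[\rho,0\oplus\sigma],\qquad\pi_*\rho=\id_\bA\oplus\pi_*\sigma .
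\]
Form $K$ and $G$ from the restriction of $\sigma$ to $H=H'J_0$. For $x\in\bE_0$, the operator $\rho(\pi x)-x\oplus\sigma(\pi x)$ is compact and is killed by $\pi_*$, so it belongs to $\bK_K$. We may thus regard $\rho$ as a morphism $\bA\to\bG$ splitting the quotient map $p:G\to A$.

We claim that $[\rho]=i_*s$. The difference is killed by $p_*$. By Proposition \ref{prop:exact} and Morita invariance, it lies in $i_*\KC(A,J_0)$. So $[\rho]=i_*s'$ for some $s'\in\KC(A,E_0)$. Let $\nu$ be the natural representation of $\bG$ on $E_0\oplus H'$, and put $c=[\nu,0\oplus\sigma p]\in\KC(G,E_0)$. Then $c\circ[i]=[\id_{E_0}]$ and $c\circ[\rho]=s$. Hence $s'=s$, as claimed.

It follows that $\Lambda\rho:\bA\to M_2(\bE)$ has class $s$ and covers $\theta\oplus0$. By cancellation there is a column $v\in M_{2,1}(B_\omega)$ with $v^*v=1$ and $vv^*=\Lambda\rho(1)$. The first entry of $q(v)$ is a unitary and the second is zero. Since unitaries lift, we can arrange that the first entry is $1$. Then $v$ has entries in $E$, and $v^*\Lambda\rho(\cdot)v$ is a lift with class $s$.

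(2) Choose $E_0$ containing both images, and so that the classes agree in $\KC(A,E_0)$. The map $E_0\to A$ splits, so $\KC(A,J_0)\to\KC(A,E_0)$ is injective. Hence the Cuntz pair $(\phi,\psi)$ on the module $J_0$ has class zero. Take $\sigma$ and $u_n$ from (K3), and form $G$ from $\sigma$. Then $\Ad u_n\circ i\phi\to i\psi$ in $\bG$. The unitaries $1+\Lambda(u_n-1)\in M_2(B_\omega)$ therefore conjugate $\phi\oplus0$ approximately to $\psi\oplus0$. They asymptotically commute with $1\oplus0$, so the polar parts of their upper left entries give $\phi\approx_u\psi$.
\end{proof}

\section{From von Neumann to C*-classification}

\subsection{The classification theorem}

Let $A,B\in\fN$ carry amenable outer actions. Suppose that $\bar\bA$ and $\bar\bB$ have been identified, preserving $\|\cdot\|_2$, and call the common completion $M$. We allow a larger algebra $N\supset M$, which is either $M$ itself or a tracial ultrapower of $M$. The second choice is needed only for Theorem \ref{C}.

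\begin{prop}\label{prop:main}
Suppose that $M^\omega\subset N^\omega$ induces an isomorphism on $\KC_*(A,-)$ for every $\omega$. Let $\kappa\in\KC(A,B)$ be invertible, with $\kappa_*[1_A]=[1_B]$ and $[\iota_B]\circ\kappa=[\iota_A]$ in $\KC(A,N)$. Then $\bA\cong\bB$.
\end{prop}
\begin{proof}
Since $\kappa$ is invertible, the hypotheses are symmetric in $A$ and $B$. For $\cC$-algebras $D_0,D_1$ with morphisms $x\mapsto\bar x$ into a third one $N'$, put
\[
[D_0,D_1]_{N'}=\{(x,h,y)\in D_0\oplus C([0,1],N')\oplus D_1:\ h(0)=\bar x,\ h(1)=\bar y\}.
\]
Let $p_0,p_1$ be its projections to $D_0,D_1$, and let $t$ denote reversal of paths. We write
\[
P=[A,B]_N,\qquad P_\omega(A,B)=[A,B_\omega]_{N^\omega},
\]
and define $P_\omega(B,A)$ and $P_\omega(A,A)$ likewise. Note that $P\subset P_\omega(A,B)$.

\emph{Step 1: construction of lifts.} Let $\theta$ be the inclusion $A\subset M^\omega=B^\omega$, and let $E\subset B_\omega$ be as in Section 4. Constant paths give a morphism $E\to P_\omega(A,B)$. It is the identity on the ideal $J$, and modulo $J$ it is a section of $p_0:[A,M^\omega]_{N^\omega}\to A$. The kernel of this projection is the mapping cone of $M^\omega\subset N^\omega$, on which $\KC_*(A,-)$ vanishes by hypothesis. By Proposition \ref{prop:exact} and the five lemma,
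\[
\KC(A,E)\cong\KC(A,P_\omega(A,B)).
\]
So in Theorem \ref{thm:lift} we may replace the class of a lift $\phi$ by the class of $\hat\phi:a\mapsto(a,\bar a,\phi(a))$.

The extension $0\to C_0((0,1),N)\to P\to A\oplus B\to0$ has boundary map $\pm(\iota_{A*}-\iota_{B*})$. Hence there is $s\in\KC(A,P)$ with $p_{0*}s=[\id_A]$ and $p_{1*}s=\kappa$. Fix $\omega$ on $\mathbb N$. Theorem \ref{thm:lift}(1) gives lifts $\phi:\bA\to\bB_\omega$ and $\psi:\bB\to\bA_\omega$ of the inclusions into $M^\omega$, with
\begin{equation}\label{eq:classes}
[\hat\phi]=s\ \text{ in }\KC(A,P_\omega(A,B)),\qquad[\hat\psi]=t_*s\circ\kappa^{-1}\ \text{ in }\KC(B,P_\omega(B,A)).
\end{equation}

\emph{Step 2: the lifts come from morphisms between $\bA$ and $\bB$.} Let $\omega^2$ be the product ultrafilter on $\mathbb N^2$, so that $B_{\omega^2}=(B_\omega)_\omega$. The coordinate projections induce embeddings $j_1,j_2$ of each $\omega$-ultrapower into the $\omega^2$-ultrapower, where the first coordinate is the outer one. Both embeddings fix $P$. So the lifts $j_1\phi$ and $j_2\phi$ both have class $s$, and $j_1\phi\approx_uj_2\phi$ by Theorem \ref{thm:lift}(2).

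Choose a countable dense subset of $\bA$ closed under the operations, using scalars in $\mathbb Q(i)$ and a countable dense set of morphisms of $\cC$. Exhaust it by increasing finite sets $F_k$. Represent $\phi$ by maps $\phi_n$ with $\|\phi_n(a)\|\le\|a\|$, and define pseudometrics
\[
d_k(m,n)=\inf_{u\in U(B)}\max_{a\in F_k}\|u\phi_m(a)u^*-\phi_n(a)\| .
\]
We have shown that $\lim_{m\to\omega}\lim_{n\to\omega}d_k(m,n)=0$. Choose $m_k$ with $\lim_{n\to\omega}d_k(m_k,n)<2^{-k}$, and such that $\phi_{m_k}$ satisfies the first $k$ identities defining a unital morphism up to $2^{-k}$. Then $d_k(m_k,m_{k+1})<2^{1-k}$. Suitable unitary conjugates of the $\phi_{m_k}$ therefore converge to a unital morphism $\phi':\bA\to\bB$, and $\phi\approx_u\phi'$ in $B_\omega$. In the same way, $\psi\approx_u\psi'$ for a unital morphism $\psi':\bB\to\bA$.

\emph{Step 3: the morphisms are approximate inverses.} The ultrapower $\psi_\omega:\bB_\omega\to\bA_{\omega^2}$ covers $j_1:M^\omega\to M^{\omega^2}$, and it equals $j_2\psi$ on $\bB$. So $\psi_\omega\phi$ is a lift of $A\subset M^{\omega^2}$. Its class is the image of $[\hat\phi]$ under $(a,h,y)\mapsto(a,j_1h,\psi_\omega(y))$. By \eqref{eq:classes}, this image is $j_{2*}\mu_*s$, where
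\[
\mu:P\to P_\omega(A,A),\qquad\mu(a,h,b)=(a,h,\psi(b)).
\]
We show that $\mu_*s=[\hat\iota]$, where $\iota:A\to A_\omega$ is the diagonal embedding.

Let $Q$ be the pullback of $p_1:P\to B$ and $p_0:P_\omega(B,A)\to B$. The maps $Q\to P$ and $P_\omega(B,A)\to B$ are surjections with the same kernel, and the second is split by $\hat\psi$. By exactness,
\[
\KC(A,Q)\longrightarrow\KC(A,P)\oplus\KC(A,P_\omega(B,A))
\]
is injective. Consider the morphisms $\alpha=(\id,\hat\psi p_1)$ and $\beta=(\id,t)$ from $P$ to $Q$. By \eqref{eq:classes}, both $\alpha_*s$ and $\beta_*s$ map to $(s,t_*s)$. So they are equal. Concatenation of paths is a morphism $Q\to P_\omega(A,A)$. Its composite with $\alpha$ is homotopic to $\mu$. Its composite with $\beta$ runs through a path and back, so it is homotopic to $\hat\iota p_0$. Hence $\mu_*s=[\hat\iota]\circ p_{0*}s=[\hat\iota]$.

By Theorem \ref{thm:lift}(2), $\psi_\omega\phi$ is approximately unitarily equivalent to the diagonal embedding. Also $\psi_\omega\phi\approx_uj_2\psi\phi'\approx_u\psi'\phi'$. Thus $\psi'\phi'\approx_u\id_\bA$, first in $A_{\omega^2}$ and therefore in $A$. Condition \eqref{eq:classes} is symmetric under exchanging $(\kappa,s)$ with $(\kappa^{-1},t_*s\circ\kappa^{-1})$, so also $\phi'\psi'\approx_u\id_\bB$. Elliott's two-sided intertwining, in the form proved for $\cC$-algebras in \cite{GN23}, now gives $\bA\cong\bB$.
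\end{proof}

\begin{thm}[Theorem \ref{B}]\label{thm:main}
Amenable outer actions on $A,B\in\fN$ are isomorphic if and only if there are a $\|\cdot\|_2$-preserving isomorphism $\Theta:\bar\bA\to\bar\bB$ and an invertible $\kappa\in\KC(A,B)$ with $\kappa_*[1_A]=[1_B]$ and $[\iota_B]\circ\kappa=[\Theta\circ\iota_A]$.
\end{thm}
\begin{proof}
An isomorphism of the actions induces such a pair. Conversely, identify the completions by $\Theta$ and apply Proposition \ref{prop:main} with $N=M$.
\end{proof}

\subsection{Fusion categories}

Now let $\cC$ be a fusion category. By Popa's theorem \cite{Pop90,Pop94}, any two outer actions of $\cC$ on $\cR$ are isomorphic; see \cite{BCEGP} for this formulation. Write $\bM$ for this action and $M=\cR$. We use two consequences.

First, $\bM$ is the standard model \cite{HY00}. This is the tracial completion of the increasing union of the algebra objects $\bM_n(X)=\cC(W^n,W^nX)$, where $W=\bigoplus_{Y\in\Irr(\cC)}Y$. Second, every amplification of $\bM$ is isomorphic to $\bM$. So there is an equivariant Morita self-equivalence $\Sigma$ of $M$ with right dimension $\sum_Yd(Y)^2$.

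\begin{lem}\label{lem:retract}
Let $A$ be a separable $\cC$-algebra. For every $\omega$, the map $\Res:\KC_*(A,M^\omega)\to KK_*(A,M^\omega)$ has a left inverse. It is natural with respect to morphisms between such ultrapowers.
\end{lem}
\begin{proof}
For a C*-algebra $D$, let $D^\sharp=D\otimes c_0(\Irr(\cC))$, with the action $\Gamma(\one,-)$ on the second factor. Its modules are sums $\bigoplus_YH_Y\otimes Y$, where the $H_Y$ are $D$-modules. The exterior product makes $\sharp$ a functor $KK\to\KC$. If $D$ is a $\cC$-algebra, the module functors
\[
H\mapsto\bigoplus_{Y\in\Irr(\cC)}(H\tl Y)\otimes\bar Y,\qquad H\otimes Y\mapsto H\tl Y
\]
define classes $\eta_D\in\KC(D,D^\sharp)$ and $\epsilon_D\in\KC(D^\sharp,D)$. They are natural for proper equivariant correspondences, and hence for all of $\KC$ by (K1). Put $\Ind(y)=\epsilon_D\circ y^\sharp\circ\eta_A$ for $y\in KK_*(A,D)$. This map is natural in $D$, and
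\[
\Ind\Res x=\epsilon_D\circ\eta_D\circ x=[R_D]\circ x,
\]
where $R_D=\bigoplus_Y\bD(Y)\boxtimes\bD(\bar Y)$ is the regular correspondence. It suffices to show that $\Ind\Res$ is bijective for $D=M^\omega$.

The representations $R_M$ and $\Sigma$ of $\bM$ act on finitely generated projective modules of equal dimension. A representation of $\bM_n$ on such a module is the value at $W^n$ of a module functor from $\cC$ to $M$-modules. That functor is determined up to unitary equivalence by its value at $\one$. Since $\tl\,X$ multiplies dimensions by $d(X)$, it is determined by the dimension of the given module. So $R_M$ and $\Sigma$ are unitarily equivalent on each $\bM_n$. By continuity, they are approximately unitarily equivalent on $\bM$ for $\|\cdot\|_2$.

Choosing unitaries coordinatewise, we find that $R_{M^\omega}$ and $\Sigma^\omega$ are unitarily equivalent on every separable $\cC$-subalgebra of $M^\omega$. They thus induce the same map on $\KC_*(A,M^\omega)$. This map is bijective, because $\Sigma^\omega$ is a Morita equivalence.
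\end{proof}

\begin{thm}[Theorem \ref{C}]\label{thm:fusion}
Strongly outer actions of $\cC$ on monotracial $A,B\in\fN$ satisfying the UCT are isomorphic if and only if there is an invertible $\kappa\in\KC(A,B)$ with $\kappa_*[1_A]=[1_B]$ and $\tau_B\circ\kappa_*=\tau_A$ on $K_0(A)$.
\end{thm}
\begin{proof}
Necessity is clear. For sufficiency, note that both actions are amenable and outer. Identify both completions with $\bM$, and put $N=M^{\omega_0}$ for some $\omega_0$. For every $\mathrm{II}_1$-factor $N'$, the UCT gives
\[
KK_*(A,N')\cong\Hom(K_*(A),\mathbb R).
\]
So $M^\omega\subset N^\omega$ induces an isomorphism on $KK_*(A,-)$. Both algebras are ultrapowers of $M$. By Lemma \ref{lem:retract}, the induced map on $\KC_*(A,-)$ is a retract of an isomorphism, and hence an isomorphism. The trace condition says that $[\iota_B]\circ\kappa$ and $[\iota_A]$ agree in $KK(A,N)$. By Lemma \ref{lem:retract} again, they agree in $\KC(A,N)$. Proposition \ref{prop:main} applies.
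\end{proof}

\subsection{Discrete inclusions}

Let $A\subset D$ be a C*-discrete inclusion in the sense of \cite{HHP25}, with $A\in\fN$ and $D$ separable. The bimodules occurring in $D$ generate a countable full subcategory $\cC$ of the dualizable $A$-$A$ correspondences, and $\cC$ acts outerly on $A$. By \cite[Theorem B]{HHP25}, the inclusion and its conditional expectation are recovered as a crossed product $A\rtimes\bD$. Here $\bD$ is a C*-algebra object over $\cC$ equipped with a faithful state. We call $\cC$, $\bD$ and this state, regarded as abstract data, the \emph{standard invariant}. An isomorphism between the standard invariants of two inclusions turns their actions into actions of one category.

\begin{cor}\label{cor:incl}
Consider two such inclusions whose actions are amenable, as is the case when their categories are amenable. There is an expectation preserving isomorphism between them if and only if the condition of Theorem \ref{B} holds for some isomorphism of their standard invariants.

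Suppose in addition that the categories are fusion, as for finite index inclusions of finite depth. If the smaller algebras are monotracial and satisfy the UCT, and the actions are strongly outer, then the condition of Theorem \ref{C} may be used instead.
\end{cor}
\begin{proof}
An isomorphism of inclusions induces an isomorphism of standard invariants under which the actions are isomorphic. Conversely, Theorem \ref{thm:main} or Theorem \ref{thm:fusion} gives an isomorphism of the actions. It induces an isomorphism of the crossed products by $\bD$, preserving the subalgebras and the expectations.
\end{proof}

\end{document}
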